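\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb, amsmath, enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{subs}[theorem]{}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fsl}{{\mathfrak{sl}}}
\newcommand{\Zt}{Z^{\rm top}}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\enmo}{End}
\DeclareMathOperator{\Def}{Def}
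\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\PGL}{PGL}

\numberwithin{equation}{section}
\title{Murphy's law for theta divisors of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theta function of a generic curve is locally a generic determinant. We show that theta functions of arbitrary smooth curves contain all hypersurface singularities. Given an algebraic function germ $f$, there is a triple point of a Jacobian theta divisor with local equation $\det(X+(f+q)I)$, where $X$ is the generic traceless $3\times 3$ matrix and $q$ is a nondegenerate quadratic form in new variables. If $f$ has an isolated singularity, a double point suffices. The Petri map at these points has a one-dimensional kernel. As a consequence, the monodromy conjecture for theta divisors of Jacobians is equivalent to the monodromy conjecture for all hypersurfaces. We also show that every fat point and every isolated complete intersection singularity occurs on the scheme of pencils of a smooth curve.
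\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This work is motivated by the problem of describing the singularities of the theta divisor of an arbitrary curve. Budur \cite{Bu} solved it for generic curves, where the local model is a generic determinant. Budur-Doan \cite{BD2} solved it for hyperelliptic curves, where the model is a Hankel determinant; see also Schnell-Yang \cite{SY}. In both cases there are finitely many models in each genus, a log resolution is known, and the monodromy conjecture holds. Questions about the remaining curves are raised in \cite[\S 4]{BD1}. There are reasons to hope for a tame answer. For every curve the theta divisor has rational singularities and its tangent cones are determinants of 1-generic matrices, by Kempf \cite{Ke}; see also \cite{BM}.

We show that the answer is wild, and that this happens as soon as the hypothesis of \cite{Bu} fails by one dimension. The results are as follows.

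Let $C$ be a smooth complex projective curve of genus $g$. Let $W^r_d\subset\pic^d(C)$ be the Brill-Noether scheme of line bundles with $h^0>r$. Then $\Theta=W^0_{g-1}$ is the theta divisor, and Riemann's theta function $\theta$ is a local equation for it. The multiplicity of $\Theta$ at $L$ is $l=h^0(L)$. The Petri map of $L$ is the multiplication
$$
\pi_L:\HH^0(C,L)\otimes\HH^0(C,\omega_C\otimes L^{-1})\to \HH^0(C,\omega_C).
$$
It is always injective if $C$ is generic, by \cite{Gi}.

\begin{theorem}[\cite{Bu}]\label{thmBu}
If $\pi_L$ is injective, then near $L$ the function $\theta$ is a unit times the determinant of an $l\times l$ matrix whose entries are part of a system of local coordinates.
\end{theorem}

The next case also has a normal form, which is easy to obtain.

\begin{prop}\label{propType}
Let $L\in\Theta$ with $h^0(L)=l$. Assume that $\ker\pi_L$ is spanned by one tensor, of rank $l$. Then there are local coordinates $(X,w)$ at $L$, with $X\in\fsl_l$, and an algebraic germ $h(w)\in\mm^2$, such that for $0\le r<l$ the scheme $W^r_{g-1}$ is defined by the minors of size $l-r$ of $X+h(w)I$. In particular,
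$$
\theta=\text{\rm unit}\cdot\det\bigl(X+h(w)I\bigr).
$$
\end{prop}

We then say that $L$ is a point of {\it type} $(l,h)$. The hypersurface $\{h=0\}$ is intrinsic, since it is the germ of $W^{l-1}_{g-1}$ at $L$. Every double point is covered by Theorem \ref{thmBu} or by Proposition \ref{propType}, because $\ker\pi_L$ contains no tensor of rank one. A point of type $(2,h)$ has local equation $xy+z^2-h^2$. For example, $h=0$ for hyperelliptic curves, and $h=w^2$ at the vanishing thetanull of a non-hyperelliptic curve of genus 4, cf. \cite{SV}.

The main result says which $h$ occur. Write $q_c=y_1z_1+\ldots+y_cz_c$, in new variables.

\begin{theorem}\label{thmMain}
Let $0\ne f\in\mm^2\subset\bC\{w_1,\ldots,w_n\}$. Assume that
\begin{itemize}
\item $l\ge 3$ and $f$ is algebraic, for example a polynomial, or
\item $l=2$ and $f$ has an isolated singularity.
\end{itemize}
Then there exist a smooth projective curve, an integer $c\ge 0$, and a point of type $(l,f+q_c)$ on the theta divisor of the curve.
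\end{theorem}

Here $f+q_c$ does not depend on the remaining coordinates. Thus for $l\ge3$ the classification is complete up to adding squares and unused variables: every algebraic germ occurs. We do not know if the same holds for $l=2$ when the singularity of $f$ is not isolated.

Theorem \ref{thmMain} is a form of Murphy's law in the sense of Vakil \cite{Va}. The spaces of curves and linear series in {\it loc. cit.} are singular because of the way the curve deforms. Here the curve is fixed, and the singular space is a hypersurface with rational singularities. Casalaina-Martin and Teixidor i Bigas \cite{CT} found that the Riemann singularity theorem can fail for theta divisors twisted by a vector bundle. No twist is allowed here.

Two steps of the proof are of independent interest. The first is about meromorphic functions on a fixed curve.

\begin{theorem}\label{thmPencil}
Let $S$ be a singular analytic germ which is zero-dimensional, or is a complete intersection with an isolated singularity. Then there exist a smooth projective curve and a base point free line bundle $A$ on it, with $h^0(A)=2$ and of some degree $d$, such that $(W^1_d,A)\simeq S$.
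\end{theorem}

No smooth factor is needed in this statement. The proof builds a nodal curve that computes the equations of $S$ by cross-ratios, and then smooths it. The idea of computing polynomials with gadgets is the one behind the universality theorems of Kempe and Mn\"ev, see \cite{KM, Va}.

The second step says that vector bundles, stable or not, have no Brill-Noether singularities beyond those of line bundles. Complete deformations and their Kuranishi matrices, whose minors define the Brill-Noether loci, are recalled in \ref{subKur}.

\begin{theorem}\label{thmRank}
Let $E$ be a vector bundle of rank at least $2$ on a smooth projective curve, and let $M$ be the Kuranishi matrix of a complete deformation of $E$ over $(T,0)$. Then there exist a smooth projective curve $C'$, a line bundle $L\in\pic^d(C')$, and a submersion $\phi:(\pic^d(C'),L)\to(T,0)$, such that $M\circ\phi$ is a Kuranishi matrix of $L$.
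\end{theorem}

This is a local version of the spectral curve construction of Beauville-Narasimhan-Ramanan \cite{BNR}. It allows us to build the required singularity with an unstable bundle of large rank, and only afterwards to move it to a Jacobian.

We turn to consequences for the invariants computed in \cite{Bu}. Let $\Zt_f(s)$ be the local topological zeta function of a germ $f$, and $b_f(s)$ its local Bernstein-Sato polynomial. By the {\it monodromy conjecture} for $f$ we mean the statement from \cite{DL1}: if $s_0$ is a pole of $\Zt_f$, then $e^{2\pi is_0}$ is an eigenvalue of the Milnor monodromy of $f$ at points arbitrarily close to the origin. By \cite{Ma2, Ka} this says that $s_0$ is congruent modulo $\bZ$ to a root of $b_f$. Set $\zeta_l(s)=\prod_{i=1}^l i/(s+i)$.

\begin{theorem}\label{thmCons}
In (i)--(iii) let $\theta$ be the germ of the theta function at a point of type $(l,h)$ with $h\ne0$.
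\begin{enumerate}[(i)]
\item With $\sigma=ls+l^2-1$,
$$
\Zt_\theta(s)=\zeta_l(s)+(-1)^{l+1}\,\frac{ls}{\sigma}\left(\Zt_h(\sigma)-\frac{1}{\sigma+1}\right).
$$
\item If $\alpha$ is a root of $b_\theta$, then $l\alpha$ is congruent modulo $\bZ$ to a root of $b_h$.
\item If $l=2$, the Milnor monodromy of $h$ on reduced cohomology is a direct summand of the square of the Milnor monodromy of $\theta$.
\item At double points of theta divisors of curves, the Milnor monodromy can have eigenvalues of arbitrarily large order and Jordan blocks of arbitrarily large size.
\item The monodromy conjecture holds for all regular functions on smooth varieties if and only if it holds for theta divisors of curves at the triple points $L$ with $\dim\ker\pi_L=1$.
\end{enumerate}
\end{theorem}

The first term in (i) is the answer for generic curves. For them the Milnor monodromy is trivial, in contrast with (iv). Part (v) shows that the cases of the monodromy conjecture in \cite{Bu, BD2} cannot be extended to all curves without proving the whole conjecture.

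\begin{subs}{\bf Organization.}
Section \ref{secDef} recalls Kuranishi matrices and proves Proposition \ref{propType}. Theorems \ref{thmRank} and \ref{thmPencil} are proved in Sections \ref{secRank} and \ref{secPencil}. Section \ref{secNets} constructs the linear series needed when $l\ge 3$. Theorems \ref{thmMain} and \ref{thmCons} are proved in Sections \ref{secMain} and \ref{secCons}.
\end{subs}

\begin{subs}{\bf Notation.}
We work over $\bC$. Curves are smooth, projective, and connected, unless called nodal. Germs are analytic and possibly non-reduced, and $\mm$ is the maximal ideal of the local ring under discussion. A function germ is {\it algebraic} if, up to a unit and a change of coordinates, it is the germ of a regular function on a smooth variety. For a matrix or tuple $X$ of functions, $(X)$ is the ideal generated by the entries. A vector bundle {\it separates} a finite set if its global sections surject onto the sum of the fibers over that set.
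\end{subs}

\section{Deformations with cohomology constraints}\label{secDef}

\begin{subs}\label{subKur}{\bf Kuranishi matrices.}
Let $E$ be a vector bundle on a curve $C$, with $h^0(E)=l$ and $h^1(E)=l'$. Consider a deformation of $E$ over a smooth germ $(T,0)$. Its derived direct image on $T$ is represented by a map
$$
M:\HH^0(E)\otimes\cO_T\to\HH^1(E)\otimes\cO_T,\qquad M(0)=0.
$$
We call $M$ the {\it Kuranishi matrix}. It is unique up to multiplication on both sides by invertible matrices, and it commutes with base change. Its minors of size $l-r$ define the locus $h^0>r$. The Kuranishi matrix of a line bundle is that of the Poincar\'e family.

The deformation is {\it complete} if its Kodaira-Spencer map $T_0T\to\HH^1(\enmo E)$ is surjective. It is then the pullback of the semi-universal deformation by a submersion, see \cite{FK}, and it is complete at all nearby points. The differential of $M$ is the Kodaira-Spencer map followed by the cup product, which is dual to the Petri map $\pi_E$. Hence, for a complete deformation and $\tau\in\HH^0(E)\otimes\HH^1(E)^\vee$,
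\begin{equation}\label{eqPetri}
\tau(M)\in\mm^2\iff\tau\in\ker\pi_E.
\end{equation}

We will need the standard formula for $M$ given by homotopy transfer, cf. \cite[\S 3]{GL}, \cite[\S 2]{Bu}. Fix hermitian metrics. Let $p:A^{0,1}(E)\to\HH^1(E)$ be the harmonic projection, and $\fh:A^{0,1}(E)\to A^0(E)$ the homotopy from Hodge theory, so that $\bar\partial\fh=1-p$. Let $T$ be the space of harmonic forms in $A^{0,1}(\enmo E)$. The operators $\bar\partial+\omega$ with $\omega\in T$ form a complete deformation, and for small $\omega$
\begin{equation}\label{eqHPL}
M(\omega)=p\omega-p\omega\fh\omega+p\omega\fh\omega\fh\omega-\ldots\quad\text{on }\HH^0(E).
\end{equation}
\end{subs}

\begin{lemma}\label{lemNF}
Let $M$ be an $l\times l$ matrix over a smooth germ, with $M(0)=0$. Assume that $\tr M\in\mm^2$ and that the traceless part $X$ of $M$ is a submersion to $\fsl_l$. Let $w$ be functions restricting to coordinates on $\Sigma=\{X=0\}$, and let $h(w)$ generate the ideal $(\tr M|_\Sigma)$. Then, after multiplication by an invertible matrix, $M=X'+h(w)I$ with $X'$ traceless and $(X',w)$ a system of coordinates.
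\end{lemma}

\begin{proof}
Write $M=X+HI$. Since $H\in\mm^2$, we have $H=vh+\tr(UX)$ with $v$ a unit and $U$ a traceless matrix with entries in $\mm$. Then $\tr(UM)=\tr(UX)$, so $v^{-1}(I-lU)M$ has trace $lh$. Its traceless part is congruent to $v(0)^{-1}X$ modulo $\mm^2$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{propType}.} Choose bases in which the generator of $\ker\pi_L$ is $\sum_{i=1}^l s_i\otimes u_i$. By (\ref{eqPetri}), Lemma \ref{lemNF} applies to the Kuranishi matrix of $L$. This matrix can be chosen with regular entries, so $h$ is algebraic. $\hfill\Box$

\section{From vector bundles to line bundles}\label{secRank}

We prove Theorem \ref{thmRank}. Let $C$ be the given curve and $k\ge2$ the rank of $E$. The following observation will be used again in Section \ref{secMain}.

\begin{lemma}\label{lemSelect}
Let $P$ be a vector space of dimension $e$, with linear maps $P\to F_x$ indexed by $x\in\Gamma$. Assume that each nonzero element of $P$ has nonzero image for at least $e$ indices. Then there are distinct $x_1,\ldots,x_e\in\Gamma$ and linear forms on the $F_{x_j}$ whose pullbacks form a basis of $P^\vee$.
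\end{lemma}

\begin{proof}
Suppose that $j<e$ indices and forms have been chosen. A nonzero element of their common kernel has nonzero image at a new index. Choose a form there which does not kill it.
\end{proof}

Apply the lemma to $P=\HH^0(\enmo E\otimes\omega_C)$ and its evaluations at the points of $C$. Let $N$ be a line bundle of large degree. Then $\enmo E\otimes N$ is globally generated and separates the points $x_j$. Since the trace form is nondegenerate, the map
$$
\HH^0(\enmo E\otimes\omega_C)\to\HH^0(N\otimes\omega_C),\qquad\Psi\mapsto\tr(\Psi\Phi),
$$
is injective for some, and hence for general, $\Phi\in\HH^0(\enmo E\otimes N)$. By Serre duality,
\begin{equation}\label{eqSurj}
\Phi:\HH^1(N^{-1})\to\HH^1(\enmo E)\quad\text{is surjective.}
\end{equation}

Let $\nu$ be the projection from the total space of $N$ to $C$, and $\lambda$ the tautological section. By Bertini, for general $\Phi$ the map $\lambda-\Phi:\nu^*(E\otimes N^{-1})\to\nu^*E$ is transversal to the rank strata. Since the total space is a surface, the corank is at most one. So $C'=\{\det(\lambda-\Phi)=0\}$ is smooth and the cokernel is a line bundle $L$ on $C'$. As in \cite[\S 3]{BNR}, $\nu:C'\to C$ is finite,
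$$
\nu_*\cO_{C'}=\cO_C\oplus N^{-1}\oplus\ldots\oplus N^{1-k},\qquad \nu_*L=E,
$$
and the summand $N^{-1}$ acts on $E$ by $\Phi$. In particular $C'$ is connected, and its genus is at least $\dim T$ if $\deg N$ is large.

The direct image under $\nu$ of the Poincar\'e family is a deformation of $E$ with the same Kuranishi matrix as $L$. Its Kodaira-Spencer map is $\HH^1(\nu_*\cO_{C'})\to\HH^1(\enmo E)$, so it is complete by (\ref{eqSurj}). Thus both $(\pic^d(C'),L)$ and $(T,0)$ map by submersions to the base of the semi-universal deformation of $E$. Since $\dim\pic^d(C')\ge\dim T$, the first map factors through the second by a submersion $\phi$. $\hfill\Box$

\section{Pencils}\label{secPencil}

We prove Theorem \ref{thmPencil}. Write $S$ as the zero scheme of $F=(F_1,\ldots,F_m):(\bC^n,0)\to(\bC^m,0)$, with all $F_j\in\mm^2$ and $m$ minimal. Then $F$ is finitely determined for contact equivalence \cite{Wa}. That is, there is $N$ such that every germ with the same $N$-jet as $F$ has zero scheme isomorphic to $S$. So we can assume that $F$ is a polynomial map of degree at most $N$. Let $T_0$ be the germ at $0$ of the vector space of all such polynomial maps. We write $a\in T_0$, with coordinates $a_j$, and set $F_a=F+a$.

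\begin{subs}{\bf Computing with cross-ratios.}
We build a family of nodal curves over $T_0$. All components are projective lines. One is called the {\it frame}, and the others are {\it cells} or {\it gates}. We consider maps to $\bP^1$ which are the identity on the frame, constant on each cell, and an isomorphism on each gate. The constant on a cell is its {\it value}.

Start with the frame $\bP^1$. Attach one cell at each of the points $0,1,\infty$, and $p_j+a_j$, where the $p_j\in\bC\setminus\{0,1\}$ are fixed and distinct. Add $n$ disjoint {\it input cells}. The values $w_1,\ldots,w_n$ of the input cells are free, and we take them near $0$.

The curve is enlarged by repeating the following step. Take $\lambda\in\bC\setminus\{0,1\}$, and three cells whose values $v_1,v_2,v_3:(T_0\times\bC^n,0)\to\bP^1$ are distinct at the origin. Attach a new gate by its points $0,1,\infty$ to unused points of the three cells, in this order. Attach a new cell to the gate at $\lambda$. Since $\PGL_2$ acts simply transitively on triples of distinct points, every map of the above kind, over any base, extends uniquely to the larger curve. The value of the new cell is $\psi(\lambda)$, where $\psi\in\PGL_2$ sends $0,1,\infty$ to $v_1,v_2,v_3$.

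Call a germ $(T_0\times\bC^n,0)\to\bP^1$ {\it computable} if it is the value of a cell after finitely many steps.
\end{subs}

\begin{lemma}
Every polynomial in $a$ and $w$ is computable.
\end{lemma}

\begin{proof}
The triple $(0,1,\infty)$ gives all constants. Let $v$ be computable. A triple $(b,v,b')$ with $b,b'$ constant gives $\mu\circ v$, where $\mu\in\PGL_2$ fixes $b,b'$ and has multiplier $\lambda$. So $\mu\circ v$ is computable if $\mu$ has exactly two fixed points and does not fix $v(0)$. An arbitrary $\mu$ equals $(\mu\mu_1^{-1})\mu_1$, and for general $\mu_1$ the two factors can be applied in turn. Hence computable germs are stable under $\PGL_2$.

The triple $(v_1,v_2,\infty)$ with $\lambda=1/2$ gives $(v_1+v_2)/2$ if $v_1(0)\ne v_2(0)$ are finite. Using translations and scalings, we see that the computable germs with finite value at the origin form a vector space. It contains $1$, the $a_j$, and the $w_i$, and it contains the inverses of its units. The identity
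$$
\frac1v-\frac1{v+1}=\frac1{v^2+v},
$$
applied after a translation of $v$, shows that it is closed under squaring. Hence it is a ring.
\end{proof}

\begin{subs}{\bf The nodal curve.}
Perform steps until the $m$ components of $F_a(w)$ are values of cells. Perform also, for each $i$, one step with the $i$-th input cell and the two cells attached to the frame at $1$ and $\infty$. Finally, glue each of the $m$ cells carrying $F_a(w)$ at one point to the cell attached to the frame at $0$. This gives a family of connected nodal curves $C_a$ over $T_0$.

Let $\varphi_0:C_0\to\bP^1$ be the map with $a=w=0$. Every deformation of $\varphi_0$ is brought by a unique element of $\PGL_2$ to one which is the identity on the frame. So, by construction, the deformations of $\varphi_0$ in this family modulo $\PGL_2$ are represented by
$$
\mathcal Z=\{F_a(w)=0\}\subset(T_0\times\bC^n,0).
$$

Let $A_0=\varphi_0^*\cO(1)$. We claim that $h^0(A_0)=2$. A section vanishing at one point of a cell, or at two points of a gate, vanishes on that component. So a section vanishing on the frame vanishes on the cells attached to it. It then vanishes on the input cells, because of the $n$ extra steps, and by induction it vanishes everywhere. This proves the claim.

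Let $e$ be the number of gates, and $b$ the number of cells attached to the frame. There are $1+n+b+2e$ components and $b+4e+m$ nodes. Hence $C_0$ has arithmetic genus $g=2e+m-n$. Also $A_0$ has degree $d=e+1$, so $l'=h^1(A_0)=e+m-n$. Thus
\begin{equation}\label{eqCount}
2l'=(g-n)+m.
\end{equation}
\end{subs}

\begin{subs}{\bf Smoothing.}
By smoothing all nodes with the same parameter $\epsilon$, extend the family to $T_0\times(\bC,0)$, with smooth fibers for $\epsilon\ne0$. The germ at $A_0$ of the relative Picard space is smooth of relative dimension $g$. In it, the relative $W^1_d$ is defined by the $2l'$ entries of the Kuranishi matrix, which is defined for nodal curves in the same way. This subscheme parametrizes the deformations of $A_0$ to which both sections extend, that is, the deformations of $\varphi_0$ modulo $\PGL_2$. So over $\epsilon=0$ it is isomorphic to $\mathcal Z$ over $T_0$.

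The central fiber $S$ has embedding dimension $n$. Hence $g-n$ of the entries have independent differentials along the fiber, and cut out a germ which is smooth of relative dimension $n$ over $T_0\times\bC$. Lifts of the functions $w_i$ on $\mathcal Z$ are relative coordinates on it. By (\ref{eqCount}) there remain $m$ entries, which form a map $F'(a,\epsilon,w)$ to $\bC^m$. The $m$-tuples $F'(a,0,w)$ and $F_a(w)$ generate the same ideal of a local ring, so they differ by an invertible matrix. We can therefore assume that $F'(a,0,w)=F_a(w)$.

The $N$-jet at $w=0$ of $F'(a,\epsilon,\cdot)$ equals $F+a$ when $\epsilon=0$. By the implicit function theorem there is $a(\epsilon)$, with $a(0)=0$, such that $F'(a(\epsilon),\epsilon,\cdot)$ has $N$-jet $F$. For small $\epsilon\ne0$, the point $(a(\epsilon),\epsilon,0)$ is a line bundle $A$ on a smooth curve, and $(W^1_d,A)\simeq S$ by finite determinacy. By semicontinuity $h^0(A)=2$. The sections of $A$ have no common zero, since those of $A_0$ have none. This proves Theorem \ref{thmPencil}. $\hfill\Box$
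\end{subs}

\section{Linear series of higher dimension}\label{secNets}

Finite determinacy is not available for general $f$. For $l\ge3$ we instead construct the singularity on a variety of higher dimension and restrict to a complete intersection curve. This is a common technique for universality theorems, cf. \cite{Va}.

If $A$ is a base point free line bundle and $s_1,\ldots,s_l$ is a basis of $\HH^0(A)$, define the vector bundle $Q$ by
\begin{equation}\label{eqQ}
0\to A^{-1}\xrightarrow{(s_i)}\cO^{\oplus l}\to Q\to0.
\end{equation}

\begin{prop}\label{propNets}
Let $S$ be a germ of a scheme of finite type over $\bC$, and let $l\ge3$. There exist a curve $C$ and a base point free line bundle $A$ of some degree $d$, with $h^0(A)=l$, such that:
\begin{enumerate}[(1)]
\item $(W^{l-1}_d,A)\simeq S$;
\item $\HH^0(C,Q)=\bC^l$;
\item $\omega_C\otimes(Q\otimes A)^\vee$ separates a general set of $\max(d,l^2)$ points.
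\end{enumerate}
\end{prop}

\begin{proof}
{\it Step 1.} Suppose that $S\subset(\bC^n,0)$ is given by polynomials, with $n\ge1$. Let $B$ be an abelian variety of dimension $n$. Substituting local parameters at $0\in B$ and taking the closure, we get a closed subscheme $\bar S\subset B$ with germ $S$ at $0$. Let $\cF$ be the twist of $\cO_{\bar S}$ by a line bundle so ample that $\cF\otimes P$ is globally generated and has no higher cohomology for all $P\in\pic^0(B)$. The Fourier-Mukai transform $\cG$ of $\cF$ is a vector bundle on the dual abelian variety $B^\vee$.

Let $R$ be a local Artinian $\bC$-algebra and $\eta:\spec R\to B$ a morphism centered at $0$. The transform of $\eta_*R$ is the line bundle $P_\eta$ on $B^\vee\times\spec R$ classified by $\eta$, viewed as a sheaf on $B^\vee$. The transform is an equivalence of derived categories \cite{Mu}. So, functorially in $R$,
\begin{equation}\label{eqFM}
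\HH^0(B^\vee,\cG^\vee\otimes P_\eta)=\Hom_B(\cF,\eta_*R)\simeq\Ann_R(I_{\bar S}R).
\end{equation}
For $R=\bC$ this shows that $\cG^\vee$ has a unique section up to scalars. This section vanishes nowhere, since at $P$ it is the evaluation of $\HH^0(\cF\otimes P)$ at $0$. By (\ref{eqFM}), it extends to $\cG^\vee\otimes P_\eta$ if and only if $\eta$ factors through $\bar S$.

Let $Y\to B^\vee$ be the projective bundle of rank one quotients of $(\cG^\vee)^{\oplus l}$, and let $A=\cO_Y(1)$. Then $\dim Y\ge3$, $\pic^0(Y)=B$, and $A^{-1}$ has no cohomology. The space $\HH^0(Y,A)$ has a basis $s_1,\ldots,s_l$, whose base locus is empty or has codimension $l\ge3$.

For a smooth connected closed subvariety $V\subset Y$, let $\Def_V$ be the functor of deformations of $(A,s_1,\ldots,s_l)|_V$, with $V$ fixed. By (\ref{eqFM}), forgetting the sections is a smooth morphism $\Def_Y\to\widehat S$ to the formal germ of $S$. Its kernel on tangent spaces has dimension $l^2-1$.

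{\it Step 2.} Consider the complex $K_V=[\cO_V\to A|_V^{\oplus l}]$ in degrees $0,1$, with differential $(s_i)$. The usual computation with \v Cech cocycles shows that $\Def_V$ has tangent space $\mathbb H^1(K_V)$ and a complete obstruction theory in $\mathbb H^2(K_V)$, both compatible with restriction. Hence, for a smooth divisor $V'\subset V$, the morphism $\Def_V\to\Def_{V'}$ is smooth and bijective on tangent spaces as soon as
\begin{equation}\label{eqVan}
\mathbb H^1(K_V(-V'))=\mathbb H^2(K_V(-V'))=0.
\end{equation}

Fix a projective embedding of $Y$. Cut $Y$ by general hypersurfaces, one at a time, down to a surface $V_2$ and then to a curve $C$. By Serre duality and Serre vanishing, for any given vector bundle $U$ on $V$ we have $\HH^i(U(-V'))=0$ for $i<\dim V$, if the hypersurface has large degree. We require this for $U=\cO,A,A^{-1}$, and on $V_2$ also for $U=Q$ and $Q\otimes A$. The last two are vector bundles because $V_2$ misses the base locus. This is where $l\ge3$ is used.

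Condition (\ref{eqVan}) follows directly if $\dim V\ge3$. On $V_2$ it follows because $K_{V_2}\simeq(Q\otimes A)[-1]$. The same vanishings give $\HH^0(C,A)=\HH^0(Y,A)$ and $\HH^0(V_2,A^{-1})=\HH^1(V_2,A^{-1})=0$. Hence $\HH^0(C,Q)=\HH^0(V_2,Q)=\bC^l$, which is (2).

Let $\widehat W$ be the formal germ of $W^{l-1}_d$ at $A|_C$. It parametrizes the deformations of $A|_C$ to which all sections extend. So $\Def_C\to\widehat W$ is smooth, with kernel of dimension $l^2-1$ on tangent spaces. It follows that the restriction $\widehat S\to\widehat W$ is smooth and bijective on tangent spaces, hence an isomorphism. It is induced by a morphism $B\to\pic^d(C)$, so (1) holds.

{\it Step 3.} Let $H$ be the hyperplane class on $V_2$, and let $C\in|NH|$. Fix $N_0\ge1$ such that $\omega_{V_2}\otimes(Q\otimes A)^\vee(N_0H)$ is globally generated. By adjunction, $\omega_C\otimes(Q\otimes A)^\vee$ is the tensor product of the restriction of this bundle with $\cO_C((N-N_0)H)$. The latter has at least $h^0(V_2,(N-N_0)H)$ independent sections, so it separates that many general points. This number grows quadratically in $N$, while $d=N(A\cdot H)$ grows linearly. So (3) holds for large $N$.
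\end{proof}

\section{Proof of Theorem \ref{thmMain}}\label{secMain}

Let $S=\{f=0\}\subset(\bC^n,0)$. Take the curve $C$ and the line bundle $A$ given by Theorem \ref{thmPencil} if $l=2$, and by Proposition \ref{propNets} if $l\ge3$. Let $g$ be the genus of $C$ and $d$ the degree of $A$. Let $M_A$ be the Kuranishi matrix of $A$, and $J=(M_A)$ the ideal of $W^{l-1}_d$.

In general $M_A$ has many more rows than columns, and $\ker\pi_A$ is large. We will pass to a vector bundle with a square Kuranishi matrix, for which only one chosen element of $\ker\pi_A$ survives.

\begin{subs}{\bf Choice of a Petri relation.}
An element $\tau=\sum_i s_i\otimes u_i$ of $\ker\pi_A$ is the same as a map
$$
\tau:Q\to\omega_C\otimes A^{-1},\qquad(b_1,\ldots,b_l)\mapsto\textstyle\sum_i b_iu_i.
$$
Thus $\ker\pi_A=\HH^0(\omega_C\otimes(Q\otimes A)^\vee)$. Let $\Delta$ be a general effective divisor of degree $g$, and let $G=\cO_C(\Delta)$. Then $h^0(G)=1$ and $h^1(G)=0$. Also $h^0(A^{-1}\otimes G)=0$, since $h^0(A)\ge2$. So (\ref{eqQ}) gives an exact sequence
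\begin{equation}\label{eqQG}
0\to\bC^l\to\HH^0(Q\otimes G)\to\HH^1(A^{-1}\otimes G)\to0,
\end{equation}
whose last term has dimension $d-1$. We view the sections of $Q\otimes G$ as sections of $Q$ with at most simple poles along $\Delta$.
\end{subs}

\begin{lemma}\label{lemTau}
There is $\tau=\sum_i s_i\otimes u_i\in\ker\pi_A$ such that:
\begin{enumerate}[(a)]
\item only scalar matrices $(z_{ij})$ satisfy $\sum_{i,j}z_{ij}u_is_j=0$;
\item if $\xi\in\HH^0(Q\otimes G)$ and $\tau(\xi)$ has no poles, then $\xi\in\bC^l$;
\item $\tau(M_A)\notin\mm J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions are Zariski open in $\tau$, so it is enough to satisfy each one separately.

The ideal $J$ is minimally generated by some coordinate functions and by $f$, taken in the remaining coordinates. The entries of $M_A$ span $J/\mm J$. So some tensor $\tau$ has $\tau(M_A)\equiv f$ modulo $\mm J$. It lies in $\ker\pi_A$ by (\ref{eqPetri}), and it satisfies (c).

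Let $l=2$. Then $Q\simeq A$, and $(u_1,u_2)=(bs_2,-bs_1)$ for a section $b$ of $\omega_C\otimes A^{-2}$. Fix $b\ne0$. Condition (a) holds because $s_1^2,s_1s_2,s_2^2$ are linearly independent. A general $\Delta$ avoids the zeros of $b$. So in (b) the section $\xi$ has no poles, and $\xi\in\HH^0(Q)=\bC^2$.

Let $l\ge3$. By Proposition \ref{propNets} (3), we can prescribe the values of $\tau$ at any $\max(d,l^2)$ points of a general finite set. Condition (a) says that $\tau$ is injective on the subspace $\HH^0(A)^{\oplus l}/\bC$ of $\HH^0(Q\otimes A)$, which has dimension $l^2-1$. It can be satisfied by Lemma \ref{lemSelect}, applied to a large general finite set.

For (b), let $\Delta'\le\Delta$ have degree at most $d$. Since $A$ is base point free, $\omega_C\otimes Q^\vee$ separates $\Delta'$. By Serre duality, $\HH^0(Q(\Delta'))=\HH^0(Q)=\bC^l$. So each nonzero element of the $(d-1)$-dimensional space $\HH^0(Q\otimes G)/\bC^l$ has more than $d$ poles. Apply Lemma \ref{lemSelect} to the polar parts at the points of $\Delta$, and prescribe $\tau$ at the $d-1$ selected points.
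\end{proof}

\begin{subs}{\bf Coordinates at $A$.}
By (a) the $u_i$ are linearly independent. Complete them to a basis of $\HH^0(\omega_C\otimes A^{-1})$, with $l+k$ elements. Then
$$
M_A=\begin{pmatrix}P\\ P'\end{pmatrix},
$$
where $P$ has size $l\times l$, $P'$ has size $k\times l$, and $\tr P=\tau(M_A)\in\mm^2$. By (a) and (\ref{eqPetri}), the traceless part $X$ of $P$ is a submersion to $\fsl_l$.

Choose entries $x=(x_i)$ of $P'$ whose differentials complete those of the coordinates of $X$ to a basis of the span of the differentials of all entries of $M_A$. The smooth germ $\{X=x=0\}$ contains $W^{l-1}_d$, and its dimension is the embedding dimension $n$. So there are coordinates $(X,x,w)$ with $J=(X,x,f(w))$. By (c), there is a unit $v$ such that
\begin{equation}\label{eqTrP}
\tr P\equiv vf\quad\text{modulo }(X,x,w)\cdot(X,x).
\end{equation}
We can also write
\begin{equation}\label{eqPprime}
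P'\equiv\textstyle\sum_i x_i\Lambda_i\quad\text{modulo }(X,f),
\end{equation}
for some matrices of functions $\Lambda_i$. The $\Lambda_i(0)$ are linearly independent, because the $x_i$ are entries of $P'$.

If $k=0$, Lemma \ref{lemNF} shows that $A$ itself has type $(l,f)$. Assume from now on that $k>0$.
\end{subs}

\begin{subs}{\bf A split bundle.}
Let $E_0=A\oplus G^{\oplus k}$, with a direct sum metric. Then $h^0(E_0)=h^1(E_0)=l+k$ and $\HH^1(E_0)=\HH^1(A)$. Let $T$ be the space of harmonic forms from \ref{subKur}. Write its elements in blocks,
$$
\omega=\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix},
$$
where $\gamma$ has values in $\Hom(A,G^{\oplus k})$ and $\beta$ in $\Hom(G^{\oplus k},A)$. Write $\gamma=\sum_j\gamma_je_j$ in a basis of harmonic forms. We can assume that $M_A$ was taken to be the matrix $M_A(\alpha)$ given by (\ref{eqHPL}). Then $X,x,w$ are functions of $\alpha$.

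Expand (\ref{eqHPL}) for $E_0$. On $\HH^0(A)$, the terms without $\gamma$ add up to $M_A(\alpha)$. The terms with $\gamma$ have no linear part, since $\HH^1(G)=0$, and their quadratic part is $-p\beta\fh\gamma$. Therefore
$$
M=\Bigl(\;M_A(\alpha)+\textstyle\sum_j\gamma_jR_j\;\Big|\;Y\;\Bigr).
$$
Here $R_j(0)=0$, and $R_j$ has linear part $-p\beta\fh e_j$. The block $Y$ has $k$ columns, and its linear part is $p\beta$ restricted to $\HH^0(G)^{\oplus k}$. Let $r_j=\tau(R_j)$, the trace of the top $l\times l$ block of $R_j$.
\end{subs}

\begin{lemma}
The functions $X,x,w,\gamma_j,r_j$, and the entries of $Y$ are part of a system of coordinates on $(T,0)$.
\end{lemma}

\begin{proof}
The linear parts of $Y$ and of the $r_j$ depend only on $\beta$, so it is enough to show that they are independent. By Serre duality, the linear forms in $\beta$ are the elements of $\HH^0(\omega_C\otimes A^{-1}\otimes G)^{\oplus k}$. The linear parts of the entries of $Y$ form a basis of the subspace $\HH^0(\omega_C\otimes A^{-1})^{\oplus k}$ of sections without poles.

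Let $e=\sum_j c_je_j$ with $c_j\in\bC$. Up to sign, the linear part of $\sum_jc_jr_j$ is $\sum_iu_i\,\fh(es_i)$. Since $\HH^1(G)=0$, we have $\bar\partial\,\fh(es_i)=es_i$. So the tuple $(\fh(es_i))_i$ defines a holomorphic section $\xi$ of $(Q\otimes G)^{\oplus k}$. Its image under (\ref{eqQG}) is the class of $e$, and $\sum_iu_i\,\fh(es_i)=\tau(\xi)$. If $\tau(\xi)$ has no poles, then $e=0$ by Lemma \ref{lemTau} (b).
\end{proof}

\begin{subs}{\bf A nearby bundle.}
Let $Y_1$ be the top $l$ rows of $Y$, and $Y_2$ the bottom $k$ rows. Let $t_0\in T$ be the point where $Y_2=\epsilon I$ and all other coordinates vanish, with $\epsilon\ne0$ small. Let $E$ be the corresponding bundle. The germ $(T,t_0)$ is a complete deformation of $E$, and $M(t_0)$ has rank $k$. From now on all germs are taken at $t_0$.

Put $Z=-Y_1Y_2^{-1}$. Then $X,x,w,\gamma,r,Z$ are part of a system of coordinates centered at $t_0$. Splitting off the invertible block $Y_2$ by row and column operations, we see that the Kuranishi matrix of $E$ is the $l\times l$ matrix
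$$
M_E=P+ZP'+\textstyle\sum_j\gamma_j\,(I\;|\;Z)\,R_j.
$$
Its trace is
\begin{equation}\label{eqTrE}
\tr M_E=\tr P+\tr(ZP')+\textstyle\sum_j\gamma_jr'_j,\qquad r_j'\equiv r_j\text{ modulo }(Z).
\end{equation}
In particular $\tr M_E\in\mm^2$. The traceless part $X'$ of $M_E$ is congruent to $X$ modulo $(Z)\cdot J+(\gamma)$. So $X'$ is a submersion, and $x,w,\gamma,r,Z$ are part of a system of coordinates on $\Sigma=\{X'=0\}$.

We now compute in the local ring of $\Sigma$. There $(X)\subset(Z)\cdot(X,x,f)+(\gamma)$. By Nakayama's Lemma,
\begin{equation}\label{eqNak}
(X)\subset(Z)\cdot(x,f)+(\gamma).
\end{equation}
Let $\fa=(x,w,\gamma)$, so that $(X)\subset\fa$. By (\ref{eqTrP}), (\ref{eqPprime}), and (\ref{eqTrE}),
$$
\tr M_E\equiv vf+\textstyle\sum_ix_i\tr(Z\Lambda_i)+\sum_j\gamma_jr_j'\quad\text{modulo }\ \fa\cdot(X,x)+(Z)\cdot(X,f).
$$
By (\ref{eqNak}), the error term lies in
$$
\mm\cdot(f)+(\fa+\mm^2)\cdot(x)+(\fa+(Z))\cdot(\gamma).
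$$
Hence on $\Sigma$
$$
\tr M_E=v'f+\textstyle\sum_ix_i\mu_i+\sum_j\gamma_j\nu_j,
$$
where $v'$ is a unit, $\mu_i\equiv\tr(Z\Lambda_i(0))$ modulo $\fa+\mm^2$, and $\nu_j\equiv r_j$ modulo $\fa+(Z)$. Since the $\Lambda_i(0)$ are linearly independent, the functions $w,x_i,\gamma_j,\mu_i/v',\nu_j/v'$ are part of a system of coordinates on $\Sigma$. In these coordinates
$$
\tr M_E|_\Sigma=v'\cdot(f(w)+q_c).
$$

By Lemma \ref{lemNF}, the Kuranishi matrix of $E$ can be written in suitable coordinates as $X''+(f+q_c)I$, with $X''\in\fsl_l$. This form is preserved under pullback by a submersion. By Theorem \ref{thmRank}, it is the Kuranishi matrix of a line bundle $L$ on a curve $C'$. The matrix is square of size $l$, so $L$ is a point of multiplicity $l$ of the theta divisor of $C'$. By (\ref{eqPetri}), $\ker\pi_L$ is spanned by the trace, which is a tensor of rank $l$. So $L$ has type $(l,f+q_c)$. $\hfill\Box$
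\end{subs}

\section{Proof of Theorem \ref{thmCons}}\label{secCons}

The invariants involved do not change under multiplication by a unit or under adding unused variables. So we take $\theta=\det(X+h(w)I)$, with $h$ a regular function on a smooth variety of dimension $n$.

We use two facts about the generic $l\times l$ determinant. Its local topological zeta function is $\zeta_l$, by \cite{Do}, cf. \cite[\S 4]{Bu}. It satisfies Cayley's identity
$$
\det(\partial)\,{\det}^{s+1}=(s+1)\cdots(s+l)\,{\det}^s.
$$

(i) Let $s$ be a positive integer and $R=\bC[[t]]$. For a germ $h$, consider the motivic integral $\mathcal I_h(s)=\int\bL^{-s\ord h}$ over the arcs centered at the origin, normalized so that $R$ has measure one. By a log resolution, it is a polynomial in classes of varieties, in $\bL^{-1}$, and in the elements $(\bL-1)/(\bL^j-1)$. The Euler characteristic $\chi$ extends to such expressions, and $\chi(\mathcal I_h(s))=\Zt_h(s)$, see \cite[\S 2.3]{DL2}. We use the Fubini theorem and the change of variables formula from \cite{CL}.

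For $a\in tR$, let
$$
K(a)=\int_{t\fsl_l(R)}\bL^{-s\ord\det(X+aI)},\qquad K_1=\int_{\fsl_l(R)}\bL^{-s\ord\det(X+I)}.
$$
Let $e=\ord a<\infty$. The region $\ord X\ge e$ contributes $\bL^{-e\sigma}K_1$ to $K(a)$, by the substitution $X=aX'$.

We claim that for $j<e$ the region $\ord X=j$ contributes equally to $K(a)$ and to $K(0)$. Write $X=t^jX'$ and $a=t^ja'$. Partition the region according to the first position $(m,i)$ at which $X'$ has a unit entry. Let $U=X'+a'I$, and let $E_{im}$ be the matrix unit. Then
$$
X''=\Bigl(I-\frac{la'}{U_{mi}}E_{im}\Bigr)U
$$
is traceless, and $\ord\det X''=\ord\det U$. Moreover $X''-X'$ is $a'$ times a regular function, and $a'\in tR$. So $X'\mapsto X''$ is a bijection of each piece onto itself, with unit Jacobian. This proves the claim.

By homogeneity, the region $\ord X\ge e$ contributes $\bL^{-(e-1)\sigma}K(0)$ to $K(0)$. Therefore
$$
K(a)=K(0)+\bL^{-e\sigma}\bigl(K_1-\bL^{\sigma}K(0)\bigr).
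$$
Put $a=h(w)$, integrate over $w$, and apply $\chi$. We obtain
\begin{equation}\label{eqAB}
\Zt_\theta(s)=\kappa_0+\kappa_1\Zt_h(\sigma),\qquad\kappa_0+\kappa_1=\chi(K_1),
\end{equation}
with $\kappa_0,\kappa_1$ independent of $h$. This did not use that $h\in\mm^2$. Taking $h=w_1$ gives
\begin{equation}\label{eqAB2}
\kappa_0+\frac{\kappa_1}{\sigma+1}=\zeta_l(s).
\end{equation}

The number $\chi(K_1)$ is the global topological zeta function of the determinant on the hyperplane $\{\tr=l\}$. This hyperplane is transversal to the rank strata, since they are cones. So the local zeta function at a point of rank $j$ is $\zeta_{l-j}$. The locus of rank $j$ in the hyperplane has the same Euler characteristic as its set of fixed points under conjugation by the diagonal torus, namely $(-1)^{j-1}\binom lj$. Using $\zeta_j(s)=s\int_0^1x^j(1-x)^{s-1}dx$, we get
$$
\chi(K_1)=\sum_{j=1}^l(-1)^{j-1}\binom lj\zeta_{l-j}(s)=\zeta_l(s)-(-1)^l\frac{s}{s+l}.
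$$
Since $\sigma+1=l(s+l)$, equations (\ref{eqAB}) and (\ref{eqAB2}) give $\kappa_1=(-1)^{l+1}ls/\sigma$. This proves (i) for all positive integers $s$, and hence as an identity of rational functions.

\smallskip
(ii) Write $b_h(s)=(s+1)\tilde b(s)$. There are differential operators $P_j$ in $w$ with $\sum_js^jP_jh^s=s\tilde b(s-1)h^{s-1}$. Let $\vartheta=t\partial_t$. For every function $\varphi$ of $t$ we have
\begin{equation}\label{eqBS}
\textstyle\sum_jP_j\bigl((\vartheta^j\varphi)|_{t=h}\bigr)=\bigl(\tilde b(\vartheta)\partial_t\varphi\bigr)|_{t=h}.
\end{equation}
Indeed, both sides are linear combinations of the derivatives $\varphi^{(i)}(h)$ with coefficients independent of $\varphi$, and they agree for all $\varphi=t^s$.

Let $D=\det(X+tI)$. Grade $\bC[X,t,s,D^{-1}]D^s$ by the degree in $(X,t)$, giving $D^s$ degree $ls$. Call a homogeneous element $\varphi$ {\it good} if $\varphi|_{t=h}\in\cD[s]\theta^{s+1}$, where $\cD$ is the sheaf of differential operators in $(X,w)$ near the origin. The element $D^{s+1}$ is good, and the partial derivatives in $X$ preserve good elements. So does $\vartheta$, because $\vartheta\varphi=(\deg\varphi-\mathsf E)\varphi$, where $\mathsf E$ is the Euler vector field in $X$. By (\ref{eqBS}), so does $\tilde b(\vartheta)\partial_t$. Now
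$$
(\tilde b(\vartheta)\partial_t)^j=\tilde b(\vartheta)\,\tilde b(\vartheta+1)\cdots\tilde b(\vartheta+j-1)\,\partial_t^j.
$$
Let $B(y)=\prod_{j=0}^{l-1}\tilde b(y+j)$. Cayley's operator is a homogeneous polynomial of degree $l$ in $\partial_t$ and the partial derivatives in $X$. It follows that $(s+1)\cdots(s+l)B(\vartheta)D^s$ is good, that is,
\begin{equation}\label{eqGood}
(s+1)\cdots(s+l)\,B(ls-\mathsf E)\,\theta^s\in\cD[s]\theta^{s+1}.
\end{equation}

Let $\alpha$ be a root of $b_\theta$. Since $b_h(-1)=0$, we can assume that $\alpha\notin\bZ$. Let $\cN\ne0$ be the direct summand of $\cD[s]\theta^s/\cD[s]\theta^{s+1}$ on which $s-\alpha$ is nilpotent. It is generated by the image of $\theta^s$.

At a point with $X\ne0$, the matrix $U=X+hI$ is nonzero. The tangent space at $U$ to its rank stratum contains all the $E_{im}U$, and one of these has nonzero trace. So $\fsl_l$ is transversal to the stratum, and $\theta$ is there a unit or a unit times a generic determinant. Hence $\cN$ is supported on $\{X=0\}$. By Kashiwara's equivalence, $\mathsf E$ acts on $\cN$ locally finitely with integer eigenvalues. By (\ref{eqGood}), $B(ls-\mathsf E)$ is not injective on $\cN$. So $B$ has a root in $l\alpha+\bZ$, which proves (ii).

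\smallskip
(iii) Here $\theta=h^2+\det X$, and $\det X$ is a nondegenerate quadratic form. By the Thom-Sebastiani theorem \cite{Mas}, adding such a form only shifts the reduced cohomology of the Milnor fiber and multiplies the monodromy by a sign. The Milnor fiber of $h^2$ consists of two copies of that of $h$. The square of its monodromy acts on each copy as the monodromy of $h$.

\smallskip
(iv) The germs $f$ and $f+q_c$ have the same monodromy on reduced cohomology. Apply Theorem \ref{thmMain} and (iii) to $f=w^N$, and to the isolated singularities with large Jordan blocks from \cite{Ma1}.

\smallskip
(v) One implication is clear. For the other we need the formula
\begin{equation}\label{eqSusp}
\Zt_{f+yz}(s)=\frac1{(s+1)^2}+\frac{s(s+2)}{(s+1)^2}\,\Zt_f(s+1),
\end{equation}
cf. the suspension formulas in \cite{ACLM}. It is proved like (i). Let $K'(a)$ be the integral of $\bL^{-s\ord(yz+a)}$ over $y,z\in tR$, and let $e=\ord a$. Where $\ord y<e$, the substitution $z\mapsto z-a/y$ removes $a$. Where $\ord y\ge e$, the order of $yz+a$ is $e$. So
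$$
K'(a)=K'(0)+\bL^{-e(s+1)}\bigl(\bL^{-1}-\bL^{s+1}K'(0)\bigr).
$$
Since $\chi(K'(0))=(s+1)^{-2}$, this gives (\ref{eqSusp}).

Assume the conjecture at the triple points in the statement. Let $f$ be a nonzero algebraic germ vanishing at the origin, and let $s_0$ be a pole of $\Zt_f$. We can assume that $f\in\mm^2$ and $s_0\notin\bZ$. Take a point of type $(3,h)$ with $h=f+q_c$, as in Theorem \ref{thmMain}.

By (\ref{eqSusp}), $s_0-c$ is a pole of $\Zt_h$. Define $\alpha$ by $3\alpha+8=s_0-c$. Since $3\alpha\notin\bZ$, part (i) shows that $\alpha$ is a pole of $\Zt_\theta$. By assumption, $\alpha$ is congruent modulo $\bZ$ to a root of $b_\theta$. By (ii), $s_0$ is congruent modulo $\bZ$ to a root of $b_h$. So $e^{2\pi is_0}\ne1$ is a monodromy eigenvalue of $h$ at points arbitrarily close to the origin. These are critical points of $h$, so the variables of $q_c$ vanish at them. By Thom-Sebastiani, $e^{2\pi is_0}$ is an eigenvalue of the monodromy of $f$ at the corresponding points. $\hfill\Box$

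\begin{thebibliography}{ACLM}

\bibitem[ACLM]{ACLM} E. Artal Bartolo, P. Cassou-Nogu\`es, I. Luengo, A. Melle Hern\'andez, {\it Monodromy conjecture for some surface singularities.} Ann. Sci. \'Ecole Norm. Sup. 35 (2002), 605--640.

\bibitem[BM]{BM} D. Bath, M. Musta\c{t}\u{a}, {\it On singularities of determinantal hypersurfaces.} arXiv:2601.22072.

\bibitem[BNR]{BNR} A. Beauville, M.S. Narasimhan, S. Ramanan, {\it Spectral curves and the generalised theta divisor.} J. Reine Angew. Math. 398 (1989), 169--179.

\bibitem[Bu]{Bu} N. Budur, {\it Local structure of theta divisors and related loci of generic curves.} arXiv:2311.09250.

\bibitem[BD1]{BD1} N. Budur, A.-K. Doan, {\it Deformations with cohomology constraints: a review.} arXiv:2311.08052.

\bibitem[BD2]{BD2} N. Budur, A.-K. Doan, {\it Hyperelliptic Brill-Noether loci.} arXiv:2608.21301.

\bibitem[CT]{CT} S. Casalaina-Martin, M. Teixidor i Bigas, {\it Singularities of Brill-Noether loci for vector bundles on a curve.} arXiv:0710.2480.

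\bibitem[CL]{CL} R. Cluckers, F. Loeser, {\it Constructible motivic functions and motivic integration.} Invent. Math. 173 (2008), 23--121.

\bibitem[DL1]{DL1} J. Denef, F. Loeser, {\it Caract\'eristiques d'Euler-Poincar\'e, fonctions z\^eta locales et modifications analytiques.} J. Amer. Math. Soc. 5 (1992), 705--720.

\bibitem[DL2]{DL2} J. Denef, F. Loeser, {\it Motivic Igusa zeta functions.} J. Algebraic Geom. 7 (1998), 505--537.

\bibitem[Do]{Do} R. Docampo, {\it Arcs on determinantal varieties.} Trans. Amer. Math. Soc. 365 (2013), 2241--2269.

\bibitem[FK]{FK} O. Forster, K. Knorr, {\it \"Uber die Deformationen von Vektorraumb\"undeln auf kompakten komplexen R\"aumen.} Math. Ann. 209 (1974), 291--346.

\bibitem[Gi]{Gi} D. Gieseker, {\it Stable curves and special divisors: Petri's conjecture.} Invent. Math. 66 (1982), 251--275.

\bibitem[GL]{GL} M. Green, R. Lazarsfeld, {\it Higher obstructions to deforming cohomology groups of line bundles.} J. Amer. Math. Soc. 4 (1991), 87--103.

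\bibitem[KM]{KM} M. Kapovich, J. Millson, {\it Universality theorems for configuration spaces of planar linkages.} Topology 41 (2002), 1051--1107.

\bibitem[Ka]{Ka} M. Kashiwara, {\it Vanishing cycle sheaves and holonomic systems of differential equations.} Lecture Notes in Math. 1016, Springer, 1983, 134--142.

\bibitem[Ke]{Ke} G. Kempf, {\it On the geometry of a theorem of Riemann.} Ann. of Math. 98 (1973), 178--185.

\bibitem[Ma1]{Ma1} B. Malgrange, {\it Letter to the editors.} Invent. Math. 20 (1973), 171--172.

\bibitem[Ma2]{Ma2} B. Malgrange, {\it Polyn\^omes de Bernstein-Sato et cohomologie \'evanescente.} Ast\'erisque 101--102 (1983), 243--267.

\bibitem[Mas]{Mas} D. Massey, {\it The Sebastiani-Thom isomorphism in the derived category.} Compositio Math. 125 (2001), 353--362.

\bibitem[Mu]{Mu} S. Mukai, {\it Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves.} Nagoya Math. J. 81 (1981), 153--175.

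\bibitem[SY]{SY} C. Schnell, R. Yang, {\it A log resolution for the theta divisor of a hyperelliptic curve.} Preprint, 2022.

\bibitem[SV]{SV} R. Smith, R. Varley, {\it Deformations of isolated even double points of corank one.} Proc. Amer. Math. Soc. 140 (2012), 4085--4096.

\bibitem[Va]{Va} R. Vakil, {\it Murphy's law in algebraic geometry: badly-behaved deformation spaces.} Invent. Math. 164 (2006), 569--590.

\bibitem[Wa]{Wa} C.T.C. Wall, {\it Finite determinacy of smooth map-germs.} Bull. London Math. Soc. 13 (1981), 481--539.

\end{thebibliography}

\end{document}
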